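\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\D}{\,\mathrm{d}}
\newcommand{\poly}{\mathrm{poly}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Frames and rational approximation: \\ near-best approximants on arbitrary sets}
\author{Claude}
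\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Best rational approximation in the complex plane is a nonconvex problem. The algorithms used for it are often very effective, but on general sets they are not guaranteed to come close to the optimum. We show that near-best approximations can always be computed. Given arbitrary data on an arbitrary finite subset of $\bbC$, a randomized polynomial-time algorithm returns a rational function of degree at most $n+N$ whose maximum error is at most $1+Cn/(N+1)$ times the best error in degree $n$, up to any prescribed tolerance. The constant $C$ is absolute. We also show that computing the best error exactly is NP-hard. The method rests on a principle from numerical frame approximation: the accuracy of a regularized fit in a redundant system is governed by the existence of small coefficients. We apply it to the system of all normalized simple poles. The two estimates that this requires are matching Bernstein and Jackson inequalities for rational approximation, and they hold on every compact set.
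\end{abstract}

\section{Introduction}\label{s:intro}

Best approximation from a linear space of functions is a convex problem. On a finite set it can be solved to any accuracy in polynomial time, whatever the data. Rational functions of a given degree do not form a linear space, because their poles are free to move. This freedom makes them far more efficient than polynomials near singularities, and explains their use in model reduction, conformal mapping and the solution of differential equations. It also makes good approximations hard to find.

To be specific, let $K\subset\bbC$ be a nonempty compact set and let $\|\cdot\|$ be the maximum norm on $K$. Write $\cR_n$ for the set of quotients of two polynomials of degree at most $n$ that have no pole on $K$. For a continuous function $f:K\to\bbC$, the best error in degree $n$ is
\[
E_n(f)=\inf_{r\in\cR_n}\|f-r\|.
\]
If $K$ and $f$ are real and the denominator is required to be positive, the condition $|fq-p|\le\lambda q$ is linear in $p$ and $q$, and linear programming applies \cite{CL}. Its complex counterpart $|fq-p|\le\lambda|q|$ is not convex. Best approximations need not be unique, even on a disc \cite{GT}, and descent methods \cite{EW,IT} aim only at local minima. The AAA and AAA-Lawson algorithms \cite{AAA,NT} usually do very well in practice, but they can fail. To our knowledge, no polynomial-time algorithm was known to come within a bounded factor of $E_n(f)$ on general sets, even if it is allowed a fixed multiple of the degree.

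Does such an algorithm exist? Can its performance be independent of the size and shape of $K$? We answer both questions affirmatively, by adapting an idea of Adcock and Huybrechs \cite{AH1,AH2}. The idea is described in \S\ref{ss:idea} and the results are stated in \S\ref{ss:results}.

\subsection{Regularized approximation in a redundant system}\label{ss:idea}

Let $\cT$ be the synthesis operator of a finite system in a Hilbert space, that is, the map from coefficients to linear combinations. The system may be arbitrarily ill-conditioned. It is shown in \cite{AH2} that a sufficiently oversampled least-squares fit, regularized at level $\epsilon$, has an error controlled by
\begin{equation}\label{eq:principle}
\inf_{\bm c}\big\{\|f-\cT\bm c\|+\epsilon\|\bm c\|\big\},
\end{equation}
where the residual is measured in both the continuous and the discrete norm. To prove that the fit is accurate, one only has to exhibit one good approximation with coefficients of moderate size. The algorithm need not find that particular approximation.

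We use this principle to avoid searching for the poles of a best approximant. Let $d(\zeta)$ be the distance from $\zeta$ to $K$, and consider the system
\begin{equation}\label{eq:system}
\phi_\zeta(z)=\frac{d(\zeta)}{z-\zeta},\qquad \zeta\in\bbC\setminus K .
\end{equation}
Each element has norm one. A \emph{coefficient vector} is a finitely supported family $\bm c=(c_\zeta)_{\zeta\notin K}$, and from now on
\[
\cT\bm c=\sum_\zeta c_\zeta\phi_\zeta,\qquad \|\bm c\|_1=\sum_\zeta|c_\zeta|.
\]
The system \eqref{eq:system} is highly redundant. It is not a frame in the Hilbert space sense, but it plays the same role, with the maximum norm for functions and the $\ell^1$-norm for coefficients.

\subsection{Main results}\label{ss:results}

Throughout the paper, $C$ denotes a positive absolute constant, whose value may change from line to line.

\medskip\noindent
\textbf{Near-best approximation in polynomial time.} For statements about complexity, $K$ is finite, the points and the values of $f$ have rational real and imaginary parts, and time is measured in bit operations.

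\begin{theorem}\label{t:main}
There is a randomized algorithm with the following property. Its input is a finite set $K\subset\bbC$, a function $f:K\to\bbC$, integers $n\ge1$ and $N\ge0$, and a rational tolerance $0<\delta<1$. It runs in time polynomial in the bit length of the input. With probability at least $2/3$, it returns $\hat r\in\cR_{n+N}$ such that
\begin{equation}\label{eq:main}
\|f-\hat r\|\le\Big(1+\frac{Cn}{N+1}\Big)E_n(f)+\delta .
\end{equation}
\end{theorem}

Nothing is assumed about $f$ or about the geometry of $K$, and the number of points does not appear in \eqref{eq:main}. For $0<\gamma\le1$, degree $(1+\gamma)n$ gives the best error up to a factor $O(1/\gamma)$, while degree $O(n/\gamma)$ gives it up to a factor $1+\gamma$. With no increase in the degree, the factor is $O(n)$. The cost is polynomial in $\log(1/\delta)$, so the result remains meaningful when $E_n(f)$ is exponentially small. Since the error can be evaluated, the probability of failure can be reduced by repetition.

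The algorithm solves two convex problems. The first supplies $n$ poles. The second is a regularized fit, of the form \eqref{eq:principle}, with these poles enriched by the system \eqref{eq:system}. The error analysis holds for every compact $K$, in which case the convex problems are infinite (Theorem \ref{t:error}).

An exact polynomial-time algorithm is not to be expected.

\begin{theorem}\label{t:hard}
Given a finite set $K\subset\bbC$, a function $f:K\to\bbC$, an integer $n$ and a rational number $\lambda$, it is NP-hard to decide whether $E_n(f)\le\lambda$.
\end{theorem}

The reduction produces an exponentially small gap, so it does not show that the trade-off in \eqref{eq:main} is optimal. In particular, we do not know whether a bounded factor is achievable with $N=0$.

\medskip\noindent
\textbf{Direct and inverse estimates on compact sets.} Theorem \ref{t:main} rests on two properties of \eqref{eq:system}. First, up to an additive constant, every $r\in\cR_n$ can be represented with coefficients of norm at most $Cn\|r\|$, however large its own residues may be. Second, every $\cT\bm c$ can be reduced to $N$ terms with an error of at most $C\|\bm c\|_1/(N+1)$. Together they show that the regularized error
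\[
\cE_\epsilon(f)=\inf_{a\in\bbC,\ \bm c}\big\{\|f-a-\cT\bm c\|+\epsilon\|\bm c\|_1\big\}
\]
is closely tied to the error of rational approximation in degree $1/\epsilon$.

\begin{theorem}\label{t:equiv}
For every nonempty compact $K\subset\bbC$, every continuous $f:K\to\bbC$ and every $n\ge1$,
\[
\frac1C\,E_n(f)\le\cE_{1/n}(f)\le\frac Cn\sum_{k=0}^{n-1}E_k(f).
\]
In particular, for $0<\alpha<1$ we have $E_n(f)=O(n^{-\alpha})$ as $n\to\infty$ if and only if $\cE_\epsilon(f)=O(\epsilon^\alpha)$ as $\epsilon\to0$.
\end{theorem}

Here $K$ may have infinitely many components or holes, or a boundary of positive area.

\subsection{Relation to other work}

The use of \eqref{eq:principle}, and of a space enriched by redundant elements, comes from \cite{AH1,AH2}. Those papers do not treat approximation with free poles. Linear fits with previously selected poles are the basis of the lightning and AAA-least squares methods \cite{GopalT,CT}. Recent theory for the AAA algorithm, for special classes of functions on an interval, can be found in \cite{DY}.

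Our first convex problem is the usual semidefinite relaxation. Its dual underlies Ruttan's sufficient condition for optimality \cite{Ruttan} and the Lawson iteration of \cite{ZYYZ}; see also \cite{Zhang}. These works identify the best approximation when the relaxation is exact. In general it is far from exact (Example \ref{ex:gap}). Gaussian rounding of such relaxations is a standard technique \cite{LSTZ}, and on its own gives a factor $O(\sqrt M)$ for a set of $M$ points. More is known on a line or a circle, where $\bar z$ is a rational function. There the relaxation yields an approximant of degree $2n$ with no loss in the error, a device used in model reduction \cite{SMD}. The theory of Hankel operators is available as well \cite{AAK,Glover}. Neither approach applies to general sets.

On a disc, the two estimates behind Theorem \ref{t:equiv} follow from theorems of Peller \cite{Peller} and Pekarskii \cite{Pekarskii}. Dyn'kin \cite{Dynkin} proved inequalities for rational functions on more general domains by cutting them off smoothly and estimating the resulting $\bar\partial$-derivative, and we borrow this device. The matching direct and inverse estimates known to us all require some regularity of the boundary. For arbitrary compact sets, Vitushkin \cite{Vitushkin} characterized the functions with $E_n(f)\to0$. A recent comparison of rational and piecewise polynomial approximation is given in \cite{Huybrechs}.

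The proof of the second estimate combines several known tools: matching of moments, as in \cite{Vitushkin}; multipole expansions \cite{GR} whose order varies with the level \cite{Sauter}; partitions into differences of dyadic squares \cite{Arya,CDPX}; and the familiar shift of dyadic grids by one third.

We are concerned here with worst-case guarantees. The constants that we obtain are large, and we make no claim that the algorithm competes with AAA in practice.

\section{Preliminaries}

This section fixes notation and states the classical results that we use.

\subsection{Integrals of simple poles}

We write $\D A$ for area measure in the plane. Since $|d(\zeta)-d(\zeta')|\le|\zeta-\zeta'|$, we have
\begin{equation}\label{eq:lip}
\|\phi_\zeta-\phi_{\zeta'}\|\le\max_{z\in K}\Big(\frac{|d(\zeta)-d(\zeta')|}{|z-\zeta|}+\frac{d(\zeta')|\zeta-\zeta'|}{|z-\zeta||z-\zeta'|}\Big)\le\frac{2|\zeta-\zeta'|}{d(\zeta)}.
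\end{equation}
For $\nu\in L^1(\bbC\setminus K)$, with norm $\|\nu\|_1$, we set $\cT\nu=\int\phi_\zeta\,\nu(\zeta)\D A(\zeta)$. Restricting $\nu$ to a compact set, dividing that set into small pieces and using \eqref{eq:lip}, we see that
\begin{equation}\label{eq:discretize}
\cT\nu\ \text{ is a uniform limit on $K$ of functions }\ \cT\bm c\ \text{ with }\ \|\bm c\|_1\le\|\nu\|_1 .
\end{equation}

\subsection{Chordal distance and Gaussian vectors}

Let $|\cdot|$ denote the Euclidean norm on $\bbC^m$. For nonzero vectors $u,v$, put
\[
\chi(u,v)=\Big(1-\frac{|\langle u,v\rangle|^2}{|u|^2|v|^2}\Big)^{1/2}.
\]
If $u$ and $v$ are unit vectors, the nonzero eigenvalues of $uu^*-vv^*$ are $\pm\chi(u,v)$. Hence, for every orthogonal projection $\Pi$,
\begin{equation}\label{eq:proj}
\big||\Pi u|^2-|\Pi v|^2\big|\le\chi(u,v).
\end{equation}
When $m=2$ we have $\chi(u,v)=|\det(u,v)|/(|u||v|)$. This is the chordal distance between the points $u_1/u_2$ and $v_1/v_2$ of the Riemann sphere, which we also denote by $\chi$. If $\omega$ is normalized area on the sphere, the open chordal disc $D(w,t)$ of radius $0<t<1$ has $\omega(D(w,t))=t^2$.

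For a polynomial map $F:\bbC\to\bbC^m$ and a point where $F(\zeta)\neq0$, let
\[
F^\#(\zeta)=\lim_{z\to\zeta}\frac{\chi(F(z),F(\zeta))}{|z-\zeta|}.
\]
This is the length of the component of $F'(\zeta)/|F(\zeta)|$ orthogonal to $F(\zeta)$. For a rational function $h$, the same limit is the spherical derivative $h^\#=|h'|/(1+|h|^2)$.

A \emph{standard Gaussian} is a complex random variable $\xi$ with density $\pi^{-1}e^{-|z|^2}$. It satisfies $\Pr(|\xi|<t)\le t^2$, and $\bbE|\xi/\xi'|=\pi/2$ if $\xi'$ is an independent copy. Standard Gaussian vectors and matrices have independent entries of this kind.

\subsection{Four classical results}\label{ss:classical}

\emph{Koebe's theorems} \cite{Duren}. If $\varphi$ is holomorphic and injective on $\{|u|<t\}$, then $|\varphi(u)-\varphi(0)|\ge|\varphi'(0)||u|/4$, and the image of $\varphi$ contains the open disc of radius $t|\varphi'(0)|/4$ about $\varphi(0)$.

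\smallskip\noindent
\emph{The Riemann--Hurwitz formula} \cite{Beardon}. A rational function of degree $k\ge1$ has $2k-2$ critical points on the sphere, counted with multiplicity. If a component of the preimage of an open disc is mapped onto that disc with degree $j$, then it contains at least $j-1$ of them.

\smallskip\noindent
\emph{The ellipsoid method} \cite[Chs.\ 3 and 4]{GLS}. Let $\cS$ be a closed convex subset of the ball of radius $R$ in $\mathbb R^m$, given by an exact separation oracle. In oracle time polynomial in $m$, $\log R$ and $\log(1/\rho)$, one can either find a rational point of $\cS$ or conclude that $\cS$ contains no ball of radius $\rho$. Likewise, a convex function on $\mathbb R^m$ that can be evaluated to any precision can be minimized over that ball to within $\rho$.

\smallskip\noindent
\emph{\L ojasiewicz's inequality} \cite[\S2.6]{BCR}. Let $a$ and $b$ be continuous semialgebraic functions on a compact semialgebraic set, and suppose that $a$ vanishes wherever $b$ does. Then $|a|\le c|b|^\kappa$ for some $c>0$ and $0<\kappa\le1$.

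\section{Representations with bounded coefficients}\label{s:rep}

A coefficient bound proportional to $\|r\|$ is not enough for Theorem \ref{t:main}, since $E_n(f)$ may be far smaller than $\|f\|$. In this section we show that a bound proportional to the \emph{error} holds once $n$ suitably chosen poles are exempt from the penalty.

\subsection{Admissible pairs}

\begin{definition}
Let $\bm p,\bm q:\bbC\to\bbC^m$ be polynomial maps of degree at most $n$, for some $m\ge1$, and let $\lambda>0$. The pair $(\bm p,\bm q)$ is \emph{$\lambda$-admissible} for $f$ if
\begin{equation}\label{eq:adm}
\bm q(z)\ne0\quad\text{and}\quad|f(z)\bm q(z)-\bm p(z)|\le\lambda|\bm q(z)|,\qquad z\in K.
\end{equation}
\end{definition}

If $\lambda>E_n(f)$, such a pair exists with $m=1$. Allowing any $m$ makes the condition convex. Indeed, let $x_j\in\bbC^{2n+2}$ list the coefficients of the $j$th components $p_j$ and $q_j$. Then $|f(z)\bm q(z)-\bm p(z)|^2$ and $|\bm q(z)|^2$ are linear functions of $\bm X=\sum_jx_jx_j^*$, and every positive semidefinite matrix $\bm X$ arises in this way.

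Given a pair, we draw a standard Gaussian vector $g\in\bbC^m$ and set
\begin{equation}\label{eq:round}
p=g^\top\bm p,\qquad q=g^\top\bm q .
\end{equation}
Almost surely $q\not\equiv0$. Let $V_q$ consist of the functions $\tilde p/q$, with $\deg\tilde p\le n$, that have no pole on $K$ after cancellation. This is a linear space contained in $\cR_n$.

\begin{theorem}\label{t:rep}
Let $n\ge1$ and $r\in\cR_n$, and let $(\bm p,\bm q)$ be $\tau$-admissible for $r$. Then, almost surely,
\[
r=v+\cT\nu\quad\text{on }K,
\]
where $v\in V_q$ and the random function $\nu$ satisfies $\bbE\|\nu\|_1\le Cn\tau$. Moreover, $v-p/q$ is a linear combination of $1$ and the functions $1/(z-\zeta)$ with $q(\zeta)=0$.
\end{theorem}

The quotient $p/q$ itself may be a poor approximation, with spurious poles on or near $K$. The theorem asserts only that its denominator is useful. The choice $m=1$, $\bm p=0$, $\bm q=1$ gives the first estimate mentioned in \S\ref{ss:results}.

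\begin{corollary}\label{c:bernstein}
Every $r\in\cR_n$ can be written on $K$ as $a+\cT\nu$, with $a\in\bbC$ and $\|\nu\|_1\le Cn\|r\|$.
\end{corollary}

We prove Theorem \ref{t:rep} after two lemmas.

\subsection{An integral estimate}

For a rational function $h$, define
\[
h^*(\zeta)=\sup_{z\in\bbC\setminus\{\zeta\}}\frac{\chi(h(z),h(\zeta))}{|z-\zeta|}.
\]

\begin{lemma}\label{l:scalar}
If $h$ has degree $k$, then $\int_\bbC h^\#h^*\D A\le20\pi k$.
\end{lemma}

\begin{proof}
We may assume that $k\ge1$. Put $H=h^*/h^\#$ away from the critical points. For $0<t<1$, call $\zeta\in\bbC$ \emph{$t$-regular} if the component of $h^{-1}(D(h(\zeta),t))$ containing $\zeta$ omits $\infty$ and $h$ is injective on it.

We claim that $H(\zeta)\le4/t$ at such a point. After a rotation of the target sphere, $h(\zeta)=0$. The inverse branch $\varphi$ with $\varphi(0)=\zeta$ is then holomorphic and injective on $\{|u|<t\}$, and $|\varphi'(0)|=1/h^\#(\zeta)$. We apply Koebe's theorems. If $z=\varphi(u)$, then
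\[
\chi(h(z),h(\zeta))\le|u|\le4h^\#(\zeta)|z-\zeta|.
\]
Every other $z$ satisfies $|z-\zeta|\ge t/(4h^\#(\zeta))$. Since $\chi\le1$, the claim follows.

Next, list the $2k-2$ critical points together with $\infty$, and fix $w$. A component of $h^{-1}(D(w,t))$ of degree $j\ge2$ contains at most $j$ preimages of $w$, and at least $j-1\ge j/2$ listed points. A component of degree one contains a single preimage of $w$, which is $t$-regular unless the component contains $\infty$. Thus the number of finite preimages of $w$ that are not $t$-regular is at most twice the number of listed points $b$ with $h(b)\in D(w,t)$. Integrating over $w$ gives
\[
\int\#\{\zeta\in\bbC:h(\zeta)=w,\ H(\zeta)>4/t\}\D\omega(w)\le4kt^2 .
\]
The Jacobian of $h$ with respect to $\D A$ and $\omega$ is $(h^\#)^2/\pi$. Therefore
\[
\int_\bbC h^\#h^*\D A=\pi\int\sum_{h(\zeta)=w}H(\zeta)\D\omega(w)\le\pi\Big(4k+\int_4^\infty\frac{64k}{s^2}\D s\Big)=20\pi k. \qedhere
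\]
\end{proof}

\begin{lemma}\label{l:vector}
Let $F:\bbC\to\bbC^m$ be a polynomial map of degree at most $k$ with no zero on $K$, and let $\beta>0$. Let $U$ be the set of points $\zeta$ such that $F(\zeta)\ne0$ and $\chi(F(\zeta),F(z))\ge\beta$ for all $z\in K$. Then
\[
\int_U\frac{F^\#(\zeta)}{d(\zeta)}\D A(\zeta)\le\frac{Ck}\beta .
\]
\end{lemma}

\begin{proof}
Let $G$ be a standard Gaussian $2\times m$ matrix, and let $h$ be the quotient of the two components of $GF$. Its degree is at most $k$. Fix $\zeta\in U$ with $F^\#(\zeta)>0$, and a point $z\in K$ with $|z-\zeta|=d(\zeta)$. Put $u=F(\zeta)/|F(\zeta)|$ and $v=F(z)/|F(z)|$. Let $u_1$ and $u_2$ be the normalized components of $v$ and $F'(\zeta)$ orthogonal to $u$. Almost surely,
\[
\chi(h(\zeta),h(z))=\chi(u,v)\frac{|\det(Gu,Gu_1)|}{|Gu||Gv|},\qquad
h^\#(\zeta)=F^\#(\zeta)\frac{|\det(Gu,Gu_2)|}{|Gu|^2}.
\]
For $j=1,2$, the vector $Gu_j$ is independent of $Gu$. So $|\det(Gu,Gu_j)|/|Gu|$ is the modulus of a standard Gaussian, and is less than $1/3$ with probability at most $1/9$. By Markov's inequality, each of $|Gu|$ and $|Gv|$ exceeds $4$ with probability at most $1/8$. Hence both fractions above are at least $1/12$ with probability at least $1/2$. It follows that
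\[
\bbE\big[h^\#(\zeta)h^*(\zeta)\big]\ge\frac{\beta}{288}\,\frac{F^\#(\zeta)}{d(\zeta)}.
\]
We integrate over $U$ and apply Lemma \ref{l:scalar} to each realization of $h$.
\end{proof}

\subsection{Construction of the representation}

\begin{proof}[Proof of Theorem \ref{t:rep}]
Write $r=P/Q$ in lowest terms, and set
\[
\bm a=\frac{P\bm q-Q\bm p}{\tau},\qquad\bm b=Q\bm q,\qquad F=(\bm a,\bm b),\qquad\theta=\frac{|\bm a|^2}{|\bm a|^2+|\bm b|^2}.
\]
The map $F$ has degree at most $2n$. Near any point of the sphere, dividing $F$ by a power of a local coordinate makes it holomorphic and nonzero. Hence $\theta$ extends smoothly to the sphere. By admissibility, $F\neq0$ and $\theta\le1/2$ on $K$. By \eqref{eq:proj}, away from the zeros of $F$,
\begin{equation}\label{eq:theta}
|\theta(\zeta)-\theta(z)|\le\chi(F(\zeta),F(z)),\qquad|\nabla\theta|\le F^\#.
\end{equation}
Fix a smooth function $\psi_0$ equal to $1$ on $[0,2/3]$ and to $0$ on $[4/5,1]$, and let $\psi=\psi_0\circ\theta$. Then $\psi=1$ near $K$, and $\psi$ does not depend on $g$. Define
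\[
\Delta=r-\frac pq=\tau\,\frac{g^\top\bm a}{g^\top\bm b},\qquad\nu=\frac{\Delta\,\bar\partial\psi}{\pi d}.
\]

We first bound $\nu$. It vanishes unless $2/3\le\theta\le4/5$. Consider such a point, other than a zero of $F$. By \eqref{eq:theta}, it lies in the set $U$ of Lemma \ref{l:vector} with $\beta=1/6$. We also have $|\bm a|\le2|\bm b|$ there. Splitting $\bm a$ into components parallel and orthogonal to $\bm b$ shows that $\Delta/\tau$ is distributed as $s_1+s_2\xi/\xi'$, where $|s_1|,|s_2|\le2$ and $\xi,\xi'$ are independent standard Gaussians. Thus $\bbE|\Delta|\le(2+\pi)\tau$. By \eqref{eq:theta} and Lemma \ref{l:vector},
\[
\bbE\|\nu\|_1\le C\tau\int_U\frac{F^\#}{d}\D A\le Cn\tau .
\]
In particular, $\nu$ is almost surely integrable.

We next locate the poles of $\Delta$ in the set $\{\theta<1\}$. We may assume that $q_1\not\equiv0$. Let $Z$ be the finite set consisting of $\infty$ and the zeros of $Qq_1$. At a point of $Z$ with $\theta<1$, the locally normalized map $F$ has a value $(\bm a_0,\bm b_0)$ with $\bm b_0\ne0$. Almost surely $g^\top\bm b_0\neq0$, and then $\Delta$ is regular at that point. Outside $Z$ the function $r$ is regular, so a pole of $\Delta$ is a zero of $q$, that is, a solution of
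\[
\sum_{j\ge2}g_j\,\frac{q_j(\zeta)}{q_1(\zeta)}=-g_1 .
\]
For fixed $g_2,\ldots,g_m$, the left-hand side has finitely many critical values, so almost surely all solutions are simple. In summary, the poles of $\Delta$ in $\{\theta<1\}$ are almost surely finite, simple, and zeros of $q$. Call them $\zeta_j$, with residues $\rho_j$.

The function $\psi\Delta$ is therefore smooth on the sphere except at the points $\zeta_j$. Apply the Cauchy--Pompeiu formula to it on a large disc from which small discs about the $\zeta_j$ have been removed, and pass to the limit. For $z$ sufficiently near $K$ and different from the $\zeta_j$, this gives
\[
\Delta(z)=(\psi\Delta)(\infty)+\sum_j\frac{\psi(\zeta_j)\rho_j}{z-\zeta_j}+\frac1\pi\int_\bbC\frac{\Delta(\zeta)\,\bar\partial\psi(\zeta)}{z-\zeta}\D A(\zeta).
\]
The integral converges absolutely, since $|z-\zeta|\ge d(\zeta)/2$ on the support of $\bar\partial\psi$. The last term is holomorphic near $K$ and equals $\cT\nu$ on $K$. Let $v$ be the sum of $p/q$ and the first two terms. It has the stated form, so $qv$ is a polynomial of degree at most $n$. Near $K$ it is the difference of $r$ and the last term, so it has no pole on $K$. Hence $v\in V_q$.
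\end{proof}

\section{Reducing the number of poles}\label{s:compress}

A regularized fit in the system \eqref{eq:system} may use a very large number of poles. We now show that most of them can be discarded, provided that the others are reweighted.

\begin{theorem}\label{t:compress}
Let $C_0=10^7$. Consider finitely many distinct points $\zeta_j\in\bbC$, residues $a_j\in\bbC$ and masses $\sigma_j>0$, and let $N\ge0$. There are weights $w_j\ge0$, at most $N$ of them nonzero, such that
\begin{equation}\label{eq:compress}
\Big|\sum_j\frac{(1-w_j)a_j}{z-\zeta_j}\Big|\le\frac{C_0}{N+1}\sum_j\sigma_j
\end{equation}
at every $z\notin\{\zeta_j\}$ satisfying $|a_j|\le\sigma_j|z-\zeta_j|$ for all $j$. For rational input, the weights can be computed in polynomial time.
\end{theorem}

Take $a_j=c_{\zeta_j}d(\zeta_j)$ and $\sigma_j=|c_{\zeta_j}|$. Then every $z\in K$ satisfies the condition of the theorem. Hence for every $\bm c$ there is a vector $\hat{\bm c}$ with at most $N$ nonzero entries such that
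\begin{equation}\label{eq:jackson}
\|\cT\bm c-\cT\hat{\bm c}\|\le\frac{C_0}{N+1}\|\bm c\|_1 .
\end{equation}
The rate $1/N$ is essential, since it has to offset the factor $n$ in Theorem \ref{t:rep}. The usual bound for a random selection of terms decays only like $1/\sqrt N$.

\subsection{Splitting the Cauchy kernel}

For $\alpha\in\{0,1/3\}^2$, \emph{grid $\alpha$} consists of the squares
\[
2^{-j}\big([0,1)^2+m+(-1)^j\alpha\big),\qquad j\in\bbZ,\quad m\in\bbZ^2 .
\]
In each grid, every square is the union of four children, so any two squares are nested or disjoint. The squares with $\alpha=(0,0)$ are called \emph{standard}. At side length $\ell$, parallel shifted and unshifted grid lines are at least $\ell/3$ apart. Hence any axis-parallel square of side less than $\ell/3$ lies in a square of side $\ell$ from one of the four grids.

For $z\ne\zeta$, let $A\ni z$ and $B\ni\zeta$ be the largest standard squares of equal side $\ell$ whose closures are disjoint. Every pair in $A\times B$ leads to the same $A$ and $B$. Since the parents of $A$ and $B$ touch, $A\cup B$ lies in a square of side $4\ell$, and hence in a square of side $16\ell$ from some grid $\alpha$. We call the first such $\alpha$, in a fixed order, the \emph{colour} of $(z,\zeta)$. Let $k_\alpha(z,\zeta)$ equal $1/(z-\zeta)$ on pairs of colour $\alpha$, and zero on all other pairs. Then
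\[
\frac1{z-\zeta}=\sum_\alpha k_\alpha(z,\zeta).
\]
A \emph{ring} of grid $\alpha$ is a set $R\setminus R'$, where $R$ is a square of that grid and $R'$ is either empty or a square of that grid contained in $R$.

\begin{lemma}\label{l:multipole}
Let $X$ be a ring of grid $\alpha$ and let $k\ge0$ be an integer. There is a complex linear space $W(X,k)$ of functions on $X$, of dimension at most $162k$, such that for each $z\notin X$ some $u\in W(X,k)$ satisfies
\[
|k_\alpha(z,\zeta)-u(\zeta)|\le\frac{2^{-k}}{|z-\zeta|},\qquad\zeta\in X.
\]
\end{lemma}

\begin{proof}
Let $R$ be a square of grid $\alpha$ with side $\ell_R$. Its \emph{tiles} are the standard squares of side $\ell_R/8$ that meet it. There are at most $81$ of them. Suppose that a pair of colour $\alpha$ has exactly one of its two points in $R$. The square of side $16\ell$ that defines its colour meets $R$ and is not contained in $R$. It therefore contains $R$ strictly, and $\ell\ge\ell_R/8$. Thus the tile $S$ containing the point in $R$ is a subset of the corresponding square $A$ or $B$. This has two consequences. The colour does not change when that point moves within $S$. Also, its distance from the centre $c_S$ of $S$ is at most $\sqrt2/3<1/2$ times the distance of the other point from $c_S$.

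Now let $X=R\setminus R'$. Suppose first that $z\notin R$. By the above, the set of $\zeta\in X$ for which $(z,\zeta)$ has colour $\alpha$ is a union of sets $X\cap S$, where $S$ is a tile of $R$. On each of them,
\[
\Big|\frac1{z-\zeta}-\sum_{l=0}^{k-1}\frac{(\zeta-c_S)^l}{(z-c_S)^{l+1}}\Big|=\Big|\frac{\zeta-c_S}{z-c_S}\Big|^k\frac1{|z-\zeta|}\le\frac{2^{-k}}{|z-\zeta|}.
\]
So in this case the functions $\bm1_S(\zeta)(\zeta-c_S)^l$, $0\le l<k$, suffice.

Suppose next that $z\in R'$, and let $S$ be the tile of $R'$ containing $z$. The set $Y_S$ of $\zeta\in X$ for which $(z,\zeta)$ has colour $\alpha$ is the same for all $z\in S\cap R'$. The expansion above, with $z$ and $\zeta$ interchanged, shows that the functions $\bm1_{Y_S}(\zeta)(\zeta-c_S)^{-l-1}$, $0\le l<k$, suffice. We let $W(X,k)$ be the span of both families, taken over all tiles.
\end{proof}

\subsection{Balanced partitions}

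\begin{lemma}\label{l:partition}
Let $J\ge0$ be an integer and let $R_0$ be a square of grid $\alpha$. Let $\sigma$ be a finitely supported positive measure on $R_0$, of total mass at most one, in which no point has mass greater than $2^{-J-1}$. There are partitions $\cP_0=\{R_0\},\cP_1,\ldots,\cP_J$ of $R_0$ into rings, each refining the previous one, such that $\cP_t$ has at most $18\cdot2^t$ elements, each of mass at most $2^{-t}$.
\end{lemma}

\begin{proof}
We first split a ring $X=R\setminus R'$ of mass $\mu>2^{-J}$ into at most nine rings of mass at most $\mu/2$. The squares $H\subseteq R$ with $\sigma(H\cap X)>\mu/2$ form a chain. Each contains at least two points of the support, so the chain has a smallest element $H$. The intersections of $X$ with the four children of $H$ are rings of mass at most $\mu/2$, and $X\setminus H$ has mass less than $\mu/2$. If $R'\subset H$, which includes the case $R'=\emptyset$, then $X\setminus H=R\setminus H$ is a ring. Otherwise $R'$ and $H$ are disjoint, and they lie in different children of the smallest square $H'$ containing both. Then $X\setminus H$ is the union of $R\setminus H'$ and one ring in each child of $H'$.

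Starting from $R_0$, we split rings until all have mass at most $2^{-J}$. Let $\cP_t$ consist of the maximal rings of mass at most $2^{-t}$ in the resulting tree. A child has at most half the mass of its parent. So the rings of the tree with mass in $(2^{-j},2^{1-j}]$ are disjoint, and there are fewer than $2^j$ of them. Hence fewer than $2^{t+1}$ rings have mass greater than $2^{-t}$, and each has at most nine children.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:compress}]
We normalize so that $\sum_j\sigma_j=1$. If $N<10^5$, take all $w_j=0$. Otherwise, let $J$ be the largest integer with $10^5\cdot2^J\le N$. Fewer than $2^{J+1}$ indices have $\sigma_j>2^{-J-1}$. We give these the weight $w_j=1$ and disregard them from now on. Let $\sigma$ be the measure with mass $\sigma_j$ at each remaining point $\zeta_j$.

After translating and dilating the plane, and rescaling the residues accordingly, all $\zeta_j$ lie in $[1/2,3/4]^2$. This set is contained in a unit square of each grid. Lemma \ref{l:partition} gives partitions $\cP^\alpha_t$ of these four squares. For every $\alpha$, we impose the equations
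\begin{align}
\sum_{\zeta_j\in X}(1-w_j)a_j\,u(\zeta_j)&=0,&&X\in\cP_t^\alpha,\quad u\in W(X,2(J-t)),\quad0\le t\le J,\label{eq:moments}\\
\sum_{\zeta_j\in X}(1-w_j)\sigma_j&=0,&&X\in\cP^\alpha_J.\label{eq:mass}
\end{align}
Since $\sum_{t\le J}2^t(J-t)\le2^{J+1}$, they amount to at most
\[
4\cdot18\cdot648\cdot2^{J+1}+72\cdot2^J=93384\cdot2^J
\]
real linear equations. They have the nonnegative solution $w_j\equiv1$. Hence they have a basic nonnegative solution, in which the number of nonzero weights is at most the number of equations. Including the indices set aside, at most $10^5\cdot2^J\le N$ weights are nonzero.

It remains to bound the error. By \eqref{eq:mass} and nestedness, every ring $X$ in the partitions satisfies $\sum_{\zeta_j\in X}|1-w_j|\sigma_j\le2\sigma(X)$. Fix $\alpha$ and a point $z$ as in the statement, and put
\[
e(X)=\sum_{\zeta_j\in X}(1-w_j)a_j\,k_\alpha(z,\zeta_j).
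\]
Since $|a_j|\le\sigma_j|z-\zeta_j|$, we always have $|e(X)|\le2\sigma(X)$. If $X\in\cP^\alpha_t$ does not contain $z$, then \eqref{eq:moments} and Lemma \ref{l:multipole} improve this to
\[
|e(X)|\le2\cdot4^{t-J}\sigma(X).
\]
If $z$ is outside the unit square, the case $t=0$ bounds the whole contribution of colour $\alpha$ by $2\cdot4^{-J}$. Otherwise, let $X_t\in\cP_t^\alpha$ be the ring containing $z$. The unit square is the disjoint union of $X_J$ and the sets $X_{t-1}\setminus X_t$, $1\le t\le J$. The set $X_{t-1}\setminus X_t$ has mass at most $2^{1-t}$, and it is a union of rings of $\cP_t^\alpha$ that do not contain $z$. The contribution of colour $\alpha$ is therefore at most
\[
2\cdot2^{-J}+\sum_{t=1}^J2\cdot4^{t-J}\,2^{1-t}\le10\cdot2^{-J}.
\]
We add the four colours and use $N+1\le2\cdot10^5\cdot2^J$ to obtain \eqref{eq:compress}.

Finally, each square $H$ in the proof of Lemma \ref{l:partition} contains two distinct points $\zeta_j$. For rational input, all squares involved therefore have polynomial bit length. The same holds for the coefficients of \eqref{eq:moments} and \eqref{eq:mass}, using the spanning functions from Lemma \ref{l:multipole}. A basic solution can then be found by linear programming.
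\end{proof}

\subsection{Direct and inverse estimates}

Theorem \ref{t:equiv} now follows by the classical dyadic argument.

\begin{proof}[Proof of Theorem \ref{t:equiv}]
The first inequality is a consequence of \eqref{eq:jackson} with $N=n$. For the second, note that $\cE_{1/n}$ is a seminorm, that it vanishes on constants, and that it is bounded by $\|\cdot\|$. Corollary \ref{c:bernstein} and \eqref{eq:discretize} give $\cE_{1/n}(r)\le Ck\|r\|/n$ for $r\in\cR_k$.

Let $2^J\le n<2^{J+1}$ and $\eta>0$. For $0\le j\le J$, write $e_j=E_{2^j-1}(f)$ and choose $r_j\in\cR_{2^j-1}$ with $\|f-r_j\|\le e_j+\eta$. Then $r_0$ is constant, and $r_j-r_{j-1}$ has degree at most $2^{j+1}$ and norm at most $2e_{j-1}+2\eta$. Applying the seminorm to $f=r_0+\sum_{j=1}^J(r_j-r_{j-1})+(f-r_J)$ and letting $\eta\to0$, we get
\[
\cE_{1/n}(f)\le\frac Cn\sum_{j=0}^J2^je_j\le\frac Cn\sum_{k=0}^{n-1}E_k(f),
\]
because $E_k(f)$ is nonincreasing. The last assertion follows, since $\cE_\epsilon(f)$ is monotone in $\epsilon$.
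\end{proof}

\begin{remark}
The orders $n$ and $1/N$ in Corollary \ref{c:bernstein} and \eqref{eq:jackson} are both sharp. On the closed unit disc, Rouch\'e's theorem gives $E_{n-1}(z^n)=1$. An improvement of either order would contradict this for large $n$.
\end{remark}

\section{The regularized rational approximation}\label{s:alg}

\subsection{Definition and error bound}

Let $K$ be compact, let $f$ be continuous on $K$, and fix $n\ge1$ and $N\ge0$. We set $\epsilon=C_0/(N+1)$ and construct an approximation in four steps.
\begin{enumerate}
\item Find a pair $(\bm p,\bm q)$ that is $\lambda$-admissible for $f$, with $\lambda$ of the order of $E_n(f)$ or smaller.
\item Draw the denominator $q$ as in \eqref{eq:round}.
\item Find $v\in V_q$ and $\bm c$ that come within $\delta$ of the infimum
\begin{equation}\label{eq:fit}
\inf_{v\in V_q,\ \bm c}\big\{\|f-v-\cT\bm c\|+\epsilon\|\bm c\|_1\big\}.
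\end{equation}
\item Reduce $\bm c$ to $\hat{\bm c}$ as in \eqref{eq:jackson}, and return $\hat r=v+\cT\hat{\bm c}$.
\end{enumerate}
By construction $\hat r\in\cR_{n+N}$. In particular, it has no pole on $K$.

\begin{theorem}\label{t:error}
With probability at least $3/4$, there exist $v_0\in V_q$ and $\bm c_0$ such that
\begin{equation}\label{eq:witness}
\|f-v_0-\cT\bm c_0\|\le E_n(f)+\frac\lambda{N+1},\qquad\|\bm c_0\|_1\le Cn\big(E_n(f)+\lambda\big).
\end{equation}
In that case,
\begin{equation}\label{eq:error}
\|f-\hat r\|\le E_n(f)+\frac{Cn}{N+1}\big(E_n(f)+\lambda\big)+\delta .
\end{equation}
\end{theorem}

Note that $\lambda$ enters only through the second term of \eqref{eq:error}. A crude solution of the first step is therefore enough, even when a factor close to one is wanted.

\begin{proof}
Choose $r\in\cR_n$ with $\|f-r\|\le E_n(f)+\lambda/(2N+2)$. By the triangle inequality, $(\bm p,\bm q)$ is $\tau$-admissible for $r$ with $\tau=E_n(f)+2\lambda$. Theorem \ref{t:rep} and Markov's inequality show that, with probability at least $3/4$, we have $r=v_0+\cT\nu$ with $v_0\in V_q$ and $\|\nu\|_1\le Cn\tau$. By \eqref{eq:discretize} we may replace $\nu$ by a vector $\bm c_0$ of no greater norm, with an error of at most $\lambda/(2N+2)$. This proves \eqref{eq:witness}. By \eqref{eq:jackson} and the choice of $\epsilon$,
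\[
\|f-\hat r\|\le\|f-v-\cT\bm c\|+\epsilon\|\bm c\|_1\le\|f-v_0-\cT\bm c_0\|+\epsilon\|\bm c_0\|_1+\delta,
\]
which gives \eqref{eq:error}.
\end{proof}

The proof compares $\hat r$ with an unknown near-best approximant. The usual way to analyse a relaxation is to compare with the relaxed optimum instead. The next example shows that this could not have worked.

\begin{example}\label{ex:gap}
Let $K$ be the closed unit disc and $f(z)=\bar z/(1+|z|^2)$. For any rational $r$ without poles on $K$, the integral of $f-r$ around the unit circle is $\pi\I$. Hence $E_k(f)\ge1/2$ for every $k$. Now take $q_j=\binom nj^{1/2}z^j$, $0\le j\le n$, and $\bm p=\bm q'/n$. Differentiating $|\bm q|^2=(1+|z|^2)^n$ with respect to $z$ and $\bar z$ gives
\[
\frac{|f\bm q-\bm p|^2}{|\bm q|^2}=\frac1{n(1+|z|^2)^2}.
\]
So this pair is $n^{-1/2}$-admissible, although no rational function of any degree has error below $1/2$.
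\end{example}

\subsection{Computation on finite sets}

Now let $K=\{z_1,\ldots,z_M\}$ with $M\ge2$. Choose positive rational numbers $s$ and $S$ such that $s\le|z_i-z_j|\le S$ for $i\ne j$. We first replace \eqref{eq:system} by a finite system.

\begin{lemma}\label{l:net}
Let $0<\eta\le1/2$ be rational. There is an explicit set $\Lambda\subset\bbC\setminus K$ of $O\big(M\eta^{-2}\log(S/(s\eta))\big)$ points such that every $\phi_\zeta$ is within $6\eta$ of a unimodular multiple of some $\phi_{\zeta'}$, $\zeta'\in\Lambda$.
\end{lemma}

\begin{proof}
For each $i$ and each $\rho=2^j\eta s\le S/\eta$, $j\ge0$, take the points of $z_i+\eta\rho(\bbZ+\I\bbZ)$ that lie within $3\rho$ of $z_i$ and are not in $K$. Let $\Lambda$ be the union of these sets.

Given $\zeta$, let $z_i$ be a nearest point of $K$. If $\eta s\le d(\zeta)\le S/\eta$, choose $\rho$ with $\rho\le d(\zeta)<2\rho$. Then $\Lambda$ has a point within $\eta d(\zeta)$ of $\zeta$, and \eqref{eq:lip} gives an error of at most $2\eta$.

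The other two cases reduce to this one. If $d(\zeta)\le\eta s$, then $|\phi_\zeta|$ equals $1$ at $z_i$ and is at most $2\eta$ elsewhere on $K$. So $\phi_\zeta$ is within $4\eta$ of a unimodular multiple of $\phi_{z_i+\eta s}$. If $d(\zeta)\ge S/\eta$, then $\phi_\zeta$ is within $\eta$ of the unimodular constant $\phi_\zeta(z_i)$. So it is within $2\eta$ of a unimodular multiple of any $\phi_{\zeta''}$ with $d(\zeta'')=S/\eta$.
\end{proof}

A coarse net is enough for our purposes, because its error is multiplied by $\|\bm c_0\|_1$ and not by $\|f\|$.

\begin{proof}[Proof of Theorem \ref{t:main}]
If $n+N\ge M-1$, we return the polynomial interpolant. So assume that $n+N<M-1$. Let $L$ be the bit length of the input. Below, $\poly$ stands for fixed polynomials in $L$. We go through the four steps in turn.

\emph{Step 1.} Let $A_i(\bm X)$ and $B_i(\bm X)$ be the linear functions of $\bm X$ that represent $|f(z_i)\bm q(z_i)-\bm p(z_i)|^2$ and $|\bm q(z_i)|^2$. Let $\cS_\lambda$ be the set of Hermitian matrices with
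\[
\bm X\succeq\rho\bm I,\qquad\operatorname{tr}\bm X\le3,\qquad A_i(\bm X)\le\lambda^2B_i(\bm X),\quad i=1,\ldots,M .
\]
For $\rho>0$, each element of $\cS_\lambda$ defines a $\lambda$-admissible pair. We claim that, for a suitable $\rho=2^{-\poly}$, this set contains a ball of radius $\rho$ whenever $\lambda>2E_n(f)$ and $\delta\le\lambda\le4\|f\|+1$.

Take $P/Q\in\cR_n$ with $\|f-P/Q\|\le\lambda/2$, scaled so that the coefficient vector $x$ of $(P,Q)$ has norm one. Let $K_0$ consist of $n+1$ points of $K$ at which $|Q|$ is smallest, and let $\beta=\max_{K_0}|Q|$. On $K_0$ we have $|P|\le(\|f\|+\lambda)\beta$. Lagrange interpolation at $K_0$ now gives $1=|x|\le2^{\poly}\beta$. Let $y$ be the coefficient vector of $(P_0,1)$, where $P_0$ interpolates $f$ on $K_0$. Then $|y|\le2^{\poly}$. For $\bm X_0=xx^*+\gamma yy^*$ with $\gamma>0$,
\[
\lambda^2B_i(\bm X_0)-A_i(\bm X_0)\ge
\begin{cases}
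\gamma\lambda^2,&z_i\in K_0,\\
\frac34\lambda^2\beta^2-\gamma2^{\poly},&z_i\notin K_0 .
\end{cases}
\]
With a suitable $\gamma=2^{-\poly}$, all these differences are at least $2^{-\poly}$, and $\operatorname{tr}\bm X_0\le2$. The functionals $A_i$ and $B_i$ have norm at most $2^{\poly}$. Hence the claim holds for a ball centred at $\bm X_0+2\rho\bm I$.

Exact separation for $\cS_\lambda$ takes polynomial time, by symmetric Gaussian elimination. We run the ellipsoid method for $\lambda=\delta,2\delta,4\delta,\ldots$ until it returns a point $\bm X$. By the claim, this happens for some $\lambda\le4E_n(f)+\delta$.

\emph{Step 2.} The coefficient vector of $(p,q)$ is a complex Gaussian with covariance $\bm X$. Each $q(z_i)$ has variance $B_i(\bm X)\ge\rho$. So, with probability at least $0.95$, we have $|q(z_i)|^2\ge\rho/(20M)$ for all $i$. A Cholesky factor of $\bm X$ and the Gaussian variables can be generated to any accuracy $2^{-\poly}$ in polynomial time, outside an event of probability $0.01$. In this way we obtain a polynomial $\tilde q$ with rational coefficients such that $\|q/\tilde q-1\|$ is below any prescribed bound $2^{-\poly}$.

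With probability at least $3/4-0.06>2/3$, this holds together with \eqref{eq:witness}. Then $\|v_0\|\le2^{\poly}$, so we can arrange that $v_0q/\tilde q\in V_{\tilde q}$ is within $\delta$ of $v_0$. If $\tilde q$ vanishes at a point of $K$, the algorithm stops and fails.

\emph{Step 3.} Apply Lemma \ref{l:net} with $\eta=1/(2N+2)$. We can move $\bm c_0$ to $\Lambda$ without increasing its norm, at the price of an error $3\|\bm c_0\|_1/(N+1)$. Consider \eqref{eq:fit} with $v\in V_{\tilde q}$ and with $\bm c$ supported on $\Lambda$. By \eqref{eq:witness}, its minimum is at most
\[
E_n(f)+\frac{Cn}{N+1}\big(E_n(f)+\delta\big)+\delta .
\]
As unknowns we take the coefficients of the numerator of $v$ and the residues $c_\zeta d(\zeta)$. The objective is convex, and it can be evaluated to any precision in polynomial time. Comparison with zero shows that a minimizer has $\|\bm c\|_1\le\|f\|/\epsilon$ and $\|v\|\le2\|f\|+\|\bm c\|_1$. By Lagrange interpolation, it lies in a ball of radius $2^{\poly}$. The ellipsoid method therefore finds a rational solution within $\delta$ of the minimum in polynomial time.

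\emph{Step 4.} Apply Theorem \ref{t:compress} with positive rational masses $\sigma_\zeta\ge|c_\zeta|$ whose sum is at most $\|\bm c\|_1+\delta/\epsilon$. The result satisfies
\[
\|f-\hat r\|\le\Big(1+\frac{Cn}{N+1}\Big)E_n(f)+(Cn+3)\delta .
\]
Running the algorithm with $\delta/(Cn+3)$ in place of $\delta$ gives \eqref{eq:main}.
\end{proof}

\section{Hardness of best approximation}\label{s:hard}

We end with the proof of Theorem \ref{t:hard}. The idea is to force one pole into each of $n$ small clusters of points, where its residue has only four possible values. Two further clusters then test a weighted sum of the residues.

\subsection{A problem with four solutions}

Define a set $\Gamma$ of eleven points, and values $y$ on it, by
\[
\begin{array}{c|ccccc}
u&0&\pm\frac12,\ \pm\frac\I2&\pm1,\ \pm\I&\frac18&4\\[2pt]\hline
\rule{0pt}{12pt}y(u)&2&1&0&\frac32&-\frac12
\end{array}
\]
For a rational function $\varphi$ of degree at most one, let
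\[
\gamma(\varphi)=\max\Big\{|\varphi(\infty)|,\ \max_{u\in\Gamma}|\varphi(u)-y(u)|-1\Big\}.
\]

\begin{lemma}\label{l:gadget}
We have $\gamma(\varphi)=0$ if and only if $\varphi(u)=1/(1+tu)$ with $t=\pm1\pm\I$. Moreover, there is an absolute constant $0<\kappa\le1$ with the following property. If $\gamma(\varphi)\le1/10$, then $\varphi$ has a finite pole, whose residue is within $C\gamma(\varphi)^\kappa$ of one of the four numbers $(\pm1\pm\I)/2$.
\end{lemma}

\begin{proof}
If $\gamma(\varphi)\le1/10$, then $|\varphi|\le4$ on $\Gamma\cup\{\infty\}$ and
\begin{equation}\label{eq:pairs}
|\varphi(0)-\varphi(4)|\ge0.3,\qquad|\varphi(1/8)-\varphi(\infty)|\ge0.3 .
\end{equation}
So $\varphi$ is a M\"obius map with a finite pole.

If $\gamma(\varphi)=0$, then $\varphi=1/(s+tu)$ with $t\ne0$. The condition at $0$ gives $|s|\le1$, with equality only if $s=1$. The conditions at $\pm\frac12,\pm\frac\I2$ read $\Re(s+tu)\ge1/2$. Hence
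\[
\max\{|\Re t|,|\Im t|\}\le2\Re s-1\le|s|,
\]
and in particular $|t|\le\sqrt2|s|$. One of the points $u=\pm1,\pm\I$ has $\Re(\bar stu)\le-|s||t|/\sqrt2$, and the condition there gives
\[
1\le|s+tu|^2\le|s|^2+|t|\big(|t|-\sqrt2|s|\big).
\]
This forces $s=1$ and $|t|=\sqrt2$, so that $t=\pm1\pm\I$. Substitution shows that these four functions do satisfy all the conditions. Their residues are $1/t=(\pm1\pm\I)/2$.

A sequence of M\"obius maps with no convergent subsequence has a subsequence that tends to a constant at all but one point of the sphere. This is incompatible with \eqref{eq:pairs}, which involves two disjoint pairs of points. The maps with $\gamma(\varphi)\le1/10$, parametrized by their pole, residue and value at infinity, therefore form a compact semialgebraic set. The second assertion now follows from \L ojasiewicz's inequality.
\end{proof}

\subsection{The reduction}

\begin{proof}[Proof of Theorem \ref{t:hard}]
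We reduce from the NP-complete partition problem \cite{GJ}: given positive integers $s_1,\ldots,s_n$, are there signs such that $\sum_j\pm s_j=0$? Let $B=2n\max_js_j$ and $h=B^{-2k}$, where $k$ is a large absolute integer. In this proof, the constants in $O(\cdot)$ are fixed powers of $B$ that do not depend on $k$.

Put $x_j=j+1$ and $h_j=j(j+1)s_jh$. The set $K$ and the data are given by
\begin{align*}
f(x_j+h_ju)&=(1-\sqrt h)\,y(u),&&u\in\Gamma,\quad j=1,\ldots,n,\\
f(x+h\xi)&=\xi,&&\xi\in\{\pm1,\pm\I\},\quad x\in\{0,1\}.
\end{align*}
We call the last eight points the test points, and we set $\lambda=1+h^{3/2}$. This instance has polynomial bit length. Note that
\begin{equation}\label{eq:weights}
\frac{h_j}{0-x_j}-\frac{h_j}{1-x_j}=s_jh .
\end{equation}

Suppose that $\sum_je_js_j=0$ with $e_j=\pm1$. Let $t_j=e_j(1+\I)$ and
\[
r(z)=a+(1-\sqrt h)\sum_{j=1}^n\frac{h_j}{h_j+t_j(z-x_j)},
\]
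where $a$ is chosen so that $r(0)=0$. For $|z-x_j|\ge1/2$, the $j$th term of the sum is $h_j/(t_j(z-x_j))+O(h^2)$. Thus $a=O(h)$, and by Lemma \ref{l:gadget} the error on each of the $n$ clusters is at most $1-\sqrt h+O(h)$. By \eqref{eq:weights}, $r=O(h^2)$ at the test points. Hence $E_n(f)\le\lambda$ if $k$ is large enough.

Conversely, suppose that $E_n(f)\le\lambda$, and take $r\in\cR_n$ with $\|f-r\|\le1+2h^{3/2}$. Then $\|r\|\le4$. For each $j$, the values $r_1=r(x_j)$ and $r_2=r(x_j+4h_j)$ differ by at least $1/4$. Let $D_j$ be the open disc of radius $\varrho=B^lh$ about $x_j$, where $l$ is a large absolute integer fixed before $k$.

We claim that $r$ omits at most one of the $n+1$ values $5,6,\ldots,n+5$ in $D_j$. If it omitted two of them, $w$ and $w'$, then $G=(r-w)/(r-w')$ would have no zero or pole in $D_j$. This would give $|G'/G|\le4n/\varrho$ on the segment $[x_j,x_j+4h_j]$. On the other hand,
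\[
\Big|\frac{G(x_j)}{G(x_j+4h_j)}-1\Big|=\frac{|r_1-r_2|\,|w-w'|}{|r_1-w'|\,|r_2-w|}\ge\frac1{4(n+9)^2}.
\]
These two bounds are incompatible for large $l$, which proves the claim.

One of these values $w$ is therefore taken in all $n$ discs. The discs are disjoint and $\deg r\le n$, so $w$ is taken exactly once in each disc and nowhere else on the sphere. Hence
\[
\frac1{r(z)-w}=c+\sum_{j=1}^n\frac{b_j}{z-\zeta_j},\qquad\zeta_j\in D_j .
\]
On $K$, the modulus of the left-hand side lies between $1/(n+9)$ and $1$. Let $j$ maximize $|b_j|$. Comparing the values at $z=x_j$ and $z=h$ gives $|b_j|(1/\varrho-4n)\le2$. So all $b_j$ are $O(h)$, and the value at $z=h$ then shows that $|c|\ge1/(2n+18)$.

Now define
\[
\varphi_j(u)=w+\Big(c+\frac{b_j}{x_j+h_ju-\zeta_j}\Big)^{-1}.
\]
This function has degree one. Its value at infinity is $a=w+1/c$, and its residue is $\rho_j=-b_j/(c^2h_j)$. For $u\in\Gamma$ we have $r(x_j+h_ju)=\varphi_j(u)+O(h)$. At the test points,
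\[
r(x+h\xi)=a_x+O(h^2),\qquad\text{where}\quad a_x=a+\sum_j\frac{h_j\rho_j}{x-x_j}.
\]
Since $|a_x-\xi|\le1+O(h^{3/2})$ for all four $\xi$, both $a_0$ and $a_1$ are $O(h^{3/2})$. It follows that $a=O(h)$, and so $\gamma(\varphi_j)=O(\sqrt h)$. By Lemma \ref{l:gadget}, there are signs $e_j$ with $2\Re\rho_j=e_j+O(h^{\kappa/2})$. By \eqref{eq:weights},
\[
\sum_js_j\rho_j=\frac{a_0-a_1}h=O(\sqrt h).
\]
Taking real parts shows that the integer $\sum_je_js_j$ is $O(h^{\kappa/2})$. For large enough $k$ it must be zero.
\end{proof}

\end{document}
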